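\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\gap}{\bot}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\WED}{\operatorname{WED}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\bfseries\boldmath Metric Weighted Edit Distance:\\
A $(1+\eps)$-Approximation in $N^{1+o(1)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that weighted edit distance under an arbitrary metric can be
approximated within a factor $1+\eps$ in randomized $N^{1+o(1)}$ time, for
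every fixed $\eps>0$ and strings of total length $N$. The algorithm outputs
an alignment. It accesses the costs through an oracle, and its running time
does not depend on their range. The previous truly subquadratic algorithms
for general metrics achieve factor $3+\eps$ in $\widetilde O_\eps(N^{8/5})$
time and factor $3$ in $\widetilde O(N^{40/21})$ time. Our result also covers
some non-metric costs, including arbitrary nonnegative substitution costs
with a uniform gap cost.

We follow the architecture of OpenAI's recent approximation scheme for unit
costs. To carry it over to weights, we reduce edit distance to a
shortest-path problem through layers with Lipschitz costs, and we solve that
problem with no reference to strings. Every table entry in our version of the
scheme is backed by an actual path.
\end{abstract}

\section{Introduction}

The edit distance of two strings counts the fewest insertions, deletions, and
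substitutions that turn one into the other. Many applications price these
operations differently for different symbols. The prices are given by a
nonnegative function $w$ on pairs from $\Sigma\cup\{\gap\}$, where $\Sigma$ is
the alphabet and $\gap$ stands for a gap. The \emph{weighted edit distance}
$\WED_w(X,Y)$ is the cost of a cheapest alignment of $X$ with $Y$. When $w$ is
a metric, it is also the cost of a cheapest sequence of edits~\cite{Sel74,WF74}.
With $N:=|X|+|Y|$, dynamic programming takes $O(N^2)$ time~\cite{WF74}. Under
the Strong Exponential Time Hypothesis, the exponent cannot be lowered for
exact computation, even with unit costs~\cite{BI18}.

\paragraph{Approximation algorithms.}
For unit costs, Andoni, Krauthgamer, and Onak~\cite{AKO10} reached a
polylogarithmic factor in $N^{1+\delta}$ time. Constant factors followed, first
in truly subquadratic time~\cite{CDGKS20,GRS20} and then in $N^{1+\delta}$
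time~\cite{AN20}. Mao and Rubinstein~\cite{MR26} achieved factor $1+\eps$ in
$N^2/2^{\log^{\Omega(1)}N}$ time. A recent manuscript of OpenAI~\cite{OAI26}
estimates unit-cost edit distance within $1+\eps$ in expected time
$N^{1+o(1)}$, for fixed $\eps$.

Much less is known for general metrics. Kuszmaul~\cite{Kus19} obtained factor
$O(N^\delta)$ in $\widetilde O(N^{2-\delta})$ time. Factor $3+\eps$ was
obtained independently by Mader, Tavasoli, and Wang~\cite{MTW26}, in
$\widetilde O(N^{7/4}/\eps^8)$ time, and by Das, Kipouridis, and
Kociumaka~\cite{DKK26}, in $\widetilde O(N^{8/5}/\eps^{16/5})$ time.
Gorbachev~\cite{Gor26} reached factor exactly $3$ in
$\widetilde O(N^{40/21})$ time.\footnote{This bound, the two questions below,
and the lower bounds quoted later are from the first version of~\cite{Gor26}.}
He asked whether general metrics admit a constant factor in $N^{1+\delta}$
time, and whether they admit factor $1+\eps$ with even a polylogarithmic saving
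over quadratic time.

\subsection*{Our result}

We answer both questions affirmatively, under an assumption weaker than being
a metric. Call $w$ \emph{gap-consistent} if, for all $a,b\in\Sigma$,
\begin{equation}\label{eq:consistent}
 w(a,\gap)=w(\gap,a)=:g(a)\qquad\text{and}\qquad |g(a)-g(b)|\le w(a,b).
\end{equation}
Every metric is gap-consistent. So is every nonnegative cost function that
charges the same amount for all insertions and deletions.

As in~\cite{DKK26}, we work on a real RAM with exact arithmetic and
comparisons but no floor operation. A query to $w$ and a random bit each take
constant time. \emph{High probability} means probability at least $1-N^{-c}$
for a constant $c$ of our choice. We assume $N\ge16$.

\begin{theorem}[Main result]\label{thm:main}
There is a randomized algorithm that, given strings $X,Y$ of total length $N$,
oracle access to a gap-consistent cost function $w$, and $0<\eps\le1$, runs in
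time
\[
 N^{1+O\left(\frac{\log(1/\eps)+\log\log\log N}{\log\log N}\right)}
\]
and has the following guarantees:
\begin{enumerate}
\item On every outcome, it returns an alignment of $X$ with $Y$, together with
its cost.
\item With high probability, this cost is at most $(1+\eps)\WED_w(X,Y)$.
\end{enumerate}
\end{theorem}

The constant in the exponent is independent of $\eps$, $\Sigma$, and $w$. The
time is therefore $N^{1+o(1)}$ whenever $1/\eps\le(\log N)^{o(1)}$. Already for
$\eps=1$, the theorem improves both the factor and the exponent
of~\cite{MTW26,DKK26,Gor26}. For unit costs, it adds two things to the theorem
of~\cite{OAI26}: an alignment, and a bound that is joint in $N$ and $\eps$. The
$o(1)$ term decays very slowly, so the improvement is purely asymptotic.

\paragraph{Tools.}
The architecture of our algorithm is that of~\cite{OAI26}. This includes
improving a coarse table in phases, averaging propagated estimates, predicting
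narrow bands through a telescoping variance bound, combining shared samples
with online learning, and counting recursive calls by level and by round. That
work in turn builds on the shift tree and precision sampling of~\cite{AKO10}
and on the multiscale deviation argument of~\cite{MR26}. Measuring positions by
prefix mass comes from~\cite{MTW26,DKK26}, and discarding light characters
comes from~\cite{Kus19}. All statements that we need are proved below.

The unit-cost algorithm uses integer shifts, bounds the cost of an interval by
its length, and resolves single characters by symbol lookup. None of this is
available with weights. Our main contribution is a formulation that avoids all
three: a reduction to Lipschitz layers (Section~\ref{sec:strings}) and an
approximation scheme for arbitrary such layers (Theorem~\ref{thm:layers}). We
also change the scheme in two ways. Sampling only selects routes, which are
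then evaluated in full, so no table entry is ever an underestimate. In
addition, exponential weights on midpoints replace the Frank--Wolfe
optimization of~\cite{OAI26}.

\paragraph{Further related work.}
Some restriction on $w$ is necessary. Gorbachev~\cite{Gor26} proved that any
approximation needs $\Omega(N^2)$ queries if $w$ is only symmetric, or only
satisfies the triangle inequality. Another line of work assumes that nonzero
costs are at least one and that the distance is at most $k$, and it obtains
running times that are at least quadratic in $k$~\cite{GK25,Gor26,Wang26}.

\section{Technical overview}

\subsection{From characters to layers}
The \emph{mass} of a string is the sum of $g$ over its characters. After an
alignment consumes a prefix of each string, we record only the difference $y$
between their masses. We let the alignment slide along $Y$ in either direction,
paying for the mass it passes. By~\eqref{eq:consistent}, this does not lower
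the optimum. Each character of $X$ then becomes a \emph{layer}, with a cost
$f_i(y,y')$ for entering at $y$ and leaving at $y'$. This function is
$1$-Lipschitz and at least $|y'-y|$. It is also easy to approximate, because
only $O(1/\delta)$ characters of $Y$ are both near enough and heavy enough to
lower it by a $\delta$ fraction. The rest of the algorithm sees only these
functions.

\subsection{Improving estimates in rounds}
Let $L\approx\log\log N$. We arrange the layers in a tree of degree
$M\approx(\log N)^{1/5}$ and height $H$. Tables hold an upper bound for every
node and every pair of endpoints, and they are evaluated on demand. We start
with a $2^{O(L^2)}$-approximation and improve it in $O(L^2)$ phases, each made
of $T$ rounds.

An entry may read the tables of earlier rounds freely, but then every round
multiplies the running time by $2^{O(L^2)}$. We can afford only
$T\approx H/L^4$ rounds. An improvement at the leaves must therefore climb many
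levels in one round, while each entry reads only $(L/\eps)^{O(1)}$
current-round values per child.

\subsection{Predicting a route}
A \emph{route} fixes the positions at which a path passes from one child of a
node to the next. We compute reference values that are nearly subadditive over
the children. A route is \emph{balanced} if it is nearly optimal for these
values and moves in proportion to them. Unless the reference value is already
accurate, all balanced routes are close to one another, so any one of them can
serve as a \emph{guide}. A potential argument shows that an optimal path is
balanced at most nodes.

\subsection{Following the children without delay}
Each round maintains two tables. The \emph{coarse} table has one value for a
whole cell of nearby endpoint pairs. It samples a few children to select a good
guide in the cell. This transmits large improvements at once, but with a small
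loss at every level. The \emph{fine} table recovers these losses by learning a
route near the guide, with the coarse values as hints. We measure the delay by
summing an entry over all rounds. A typical level adds only an $O(\eps/L^4)$
fraction of its reference values to this sum, which is what $H/L^4$ rounds can
absorb.

\section{Preliminaries}

We write $[a\dd b]$ and $[a\dd b)$ for intervals of integers, and $\log$ has
base two. Strings are indexed from zero. The total gap cost of the first $i$
characters of $X$ is $\mu_X(i)$, and $\mu(X):=\mu_X(|X|)$; likewise for $Y$. An
alignment pairs some characters of $X$ with characters of $Y$ in order, at cost
$w(a,b)$ per pair, and pays $g$ for every other character.

\subsection{Layered instances}
A \emph{layered instance} has $n$ layers and a set $[0\dd Z)$ of
\emph{positions}. A \emph{state} is a pair $\sigma=(y,y')$ of positions, and its
\emph{drift} is $\Delta(\sigma):=y'-y$. Distances between states are taken in
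the $\ell_1$ norm. Layer $i$ has a cost function $f_i$ on states. For some
constant $c$, we require $Z\le n^c$ and
\begin{equation}\label{eq:layer}
 \max\{|\Delta(\sigma)|,n^{-c}\}\le f_i(\sigma)\le n^c,\qquad
 |f_i(\sigma)-f_i(\sigma')|\le\norm{\sigma-\sigma'}.
\end{equation}
Given $i$, $\sigma$, and $\delta\in[1/n,1]$, an oracle returns a dyadic number
of $O(\log n)$ bits in $[f_i(\sigma),(1+\delta)f_i(\sigma)]$, in time
$\delta^{-1}(\log n)^{O(1)}$.

For an interval $v=[a\dd b)$ of layers, a \emph{path} for $(v,\sigma)$ is a
sequence of positions $y_a,\ldots,y_b$ with $(y_a,y_b)=\sigma$. Its cost is
$\sum_i f_i(y_i,y_{i+1})$, and $D_v(\sigma)$ denotes the least such cost.
By~\eqref{eq:layer}, $D_v$ is $1$-Lipschitz and $D_v(\sigma)\ge|\Delta(\sigma)|$.
Put $L:=\lceil\log\log n\rceil$. Throughout, $n$ exceeds a large constant.

\begin{theorem}[Lipschitz layers]\label{thm:layers}
There is a constant $c_0>0$ with the following property. Given a layered
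instance, a state $\sigma$, and $(\log n)^{-c_0}\le\eps\le1$, a randomized
algorithm returns a path for $([0\dd n),\sigma)$ in time
$n^{1+O(\log(L/\eps)/L)}$. With high probability, its cost is at most
$(1+\eps)D_{[0\dd n)}(\sigma)$.
\end{theorem}

\subsection{Chains, certified values, and padding}
Suppose that consecutive intervals $v_1,\ldots,v_k$ partition $v$. A
\emph{chain} assigns a state $(y_j,y_j')$ to each $v_j$. Its \emph{jump cost}
for $\sigma=(y,y')$ is
\[
 |y-y_1|+\sum_{j<k}|y'_j-y_{j+1}|+|y_k'-y'|.
\]
Paths for the states of a chain can be spliced into a path for $(v,\sigma)$ by
moving their endpoints. By~\eqref{eq:layer}, this adds at most the jump cost.

A number is \emph{certified} for $(v,\sigma)$ if it comes with a path for
$(v,\sigma)$ of no greater cost. Certified values stay certified when we
increase them, take minima or averages, or sum them along a chain and add the
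jump cost. In each case, pointers to the constituent values represent the path.

We may pad an interval $v$ with up to $n|v|$ layers of cost
$|\Delta(\sigma)|+n^{-c-2}$. This raises $D_v$ by a factor of at most $1+1/n$,
and a path for the padded interval yields a path for $v$ of no greater cost.

\section{A coarse approximation}

We first adapt the shift tree of~\cite{AKO10}. The sampling must not rely on a
bound for the cost of a single layer, so we sample pairs of a child and a cost
threshold. The final descent recovers a path from estimates, in the spirit
of~\cite{CGKK18}.

\begin{lemma}[Seed]\label{lem:seed}
There is a power of two $G$ with $2^{L^2}\le G\le2^{O(L^2)}$ such that, for any
interval $v$ and state $\sigma$, one can compute a certified value
$S_v(\sigma)$ in time $|v|\,n^{O(1/L)}$. With high probability,
$S_v(\sigma)\le G\,D_v(\sigma)$.
\end{lemma}

\begin{proof}
\emph{The shift tree.}
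Let $B:=2^{L^2}$. Pad $v$ to $B^h\le B|v|$ layers, where $h=O(\log n/L^2)$, and
arrange them in a complete $B$-ary tree. For the leaf $x$ of layer $i$, put
$E_x(y):=f_i(y,y)$. For a node $x$ with children $x_1,\ldots,x_B$, put
\[
 E_x(y):=\min_z\bigl(2|y-z|+E_x^+(z)\bigr),\qquad
 E_x^+(z):=\sum_{i=1}^BE_{x_i}(z).
\]
Every $E_x$ is $2$-Lipschitz. Any choice of a position $z$ at each internal
node gives, by splicing, a path for the state $(y,y)$ whose cost is at most the
corresponding sum.

Conversely, fix an optimal path for $\sigma=(y,y')$. Suppose that it enters $x$
at position $z_x$ and pays $c_x$ within $x$. At a leaf, $E_x(z_x)\le2c_x$. At
an internal node, $|z_{x_i}-z_x|\le c_x$, so
$E_x(z_x)\le\sum_iE_{x_i}(z_{x_i})+2Bc_x$. At the root $o$, induction gives
$E_o(y)=O(Bh)D_v(\sigma)$. It thus suffices to find choices of total value
$O(E_o(y))$ and then to move the last endpoint to $y'$.

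\emph{A threshold test.}
Let $\kappa=\Theta(1/\log^2n)$ be a power of two, and let
$\lambda_k:=(1+c_1\kappa)^{k+1}$ for a large constant $c_1$. For $x$ of height
$k$, the procedure $\textsc{Test}(x,y,\beta)$ answers \emph{low} or
\emph{high}. It is correct if low implies $E_x(y)\le\lambda_k\beta$ and high
implies $E_x(y)\ge\beta/\lambda_k$. At a leaf, one oracle query suffices.

At an internal node, put $\delta:=\kappa\beta/B$. The \emph{candidates} are the
positions within distance $\beta$ of $y$ that are multiples of
$\max\{1,\lfloor\delta\rfloor\}$. Sample each pair
$(i,j)\in[1\dd B]\times[1\dd2B/\kappa]$ independently with probability
$p=\Theta(\log n/(\kappa B))$. For each sampled pair and each candidate $z$,
round $z$ down to a multiple $z'$ of $\max\{1,\lfloor\kappa j\delta\rfloor\}$.
Call $\textsc{Test}(x_i,z',j\delta)$ with fresh randomness, once per distinct
$z'$. Let $\hat E(z)$ be $\delta/p$ times the number of sampled pairs that
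answer high for $z$. Answer low exactly when $2|y-z|+\hat E(z)<\beta$ for some
candidate $z$.

\emph{Correctness of the test.}
Suppose that the recursive calls are correct. Rounding changes $E_{x_i}$ by at
most $2\kappa j\delta$. Hence, for some $\lambda=(1+O(\kappa))\lambda_{k-1}$, a
sampled pair answers high if $E_{x_i}(z)>\lambda j\delta$, and only if
$E_{x_i}(z)\ge j\delta/\lambda$. These conditions define two sets of pairs that
do not depend on the sample. The first has at least
$\min\{E_x^+(z)/\lambda,2\beta\}/\delta-B$ elements, and the second has at most
$\lambda E_x^+(z)/\delta$. By Bernstein's inequality, a fixed set of $m$ pairs
contains $pm\pm p(\kappa m+B)$ sampled pairs, except with probability
$2e^{-\kappa pB/3}$. So, with high probability, every candidate satisfies
\[
 (1-\kappa)\min\{E_x^+(z)/\lambda,2\beta\}-2\kappa\beta
 \le\hat E(z)\le(1+\kappa)\lambda E_x^+(z)+\kappa\beta.
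\]
If the answer is low, the first inequality gives
$E_x(y)\le(1+O(\kappa))\lambda\beta$. Suppose that the answer is high and
$E_x(y)<\beta$. The optimal $z$ is within $\beta/2$ of $y$, and rounding it to
a candidate costs at most $(2+2B)\delta\le4\kappa\beta$. The second inequality
then gives $E_x(y)\ge(1-O(\kappa))\beta/\lambda$.

\emph{Cost of the test.}
A sampled pair $(i,j)$ causes $O(B/(\kappa^2j))$ calls, so the expected number
of recursive calls is $B(\log n)^{O(1)}$. The expected time at height $k$ is
therefore $B^{k+O(1)}(\log n)^{O(k)}\le B^kn^{O(1/L)}$.

\emph{Recovering a path.}
All values of $E_x$ lie between $n^{-O(1)}$ and $n^{O(1)}$. Testing every power
of $1+\kappa$ in this range estimates a value within a factor $1+O(1/\log n)$.
On reaching $x$ with position $y$, compute such an estimate $\beta$ of
$E_x(y)$. For every candidate $z$ associated with $\beta$, estimate all the
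values $E_{x_i}(z)$. Choose the best candidate and continue in the children.
Each level loses a factor $1+O(1/\log n)$, so the total value is $O(E_o(y))$.

The expected time is $|v|\,n^{O(1/L)}$, and a union bound makes all tests
correct with probability at least $9/10$. Stop a run after ten times the bound
on its expected time, replacing its output by an arbitrary path. Make
$O(\log n)$ runs, evaluate their paths through the oracle, and keep the least
value.
\end{proof}

\section{Cells and reference values}

Fix the following parameters, where $\gamma$ is a sufficiently small constant
multiple of $\eps$ and the constant in $s$ is sufficiently large:
\begin{align*}
 M&=\Theta((\log n)^{1/5}),& H&=\log_Mn,& J&=M^3,& T&=\lceil H/L^4\rceil,& Q&=G^3,\\
 \eta&=\Theta(\gamma^2/L^{14}),& \rho&=\eta^2,& s&=\Theta(L^2/\rho^2),&
 \omega&=\gamma\rho/(8sM).
\end{align*}
We take $M,\gamma,\sqrt\eta,s$ to be powers of two, and we pad the instance so
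that $H$ is an integer. The number $Q$ exceeds every fixed power of $\log n$.
Since $J\omega^2=M(\gamma/L)^{O(1)}$, a small enough $c_0$ ensures
\begin{equation}\label{eq:param}
 J\le H\qquad\text{and}\qquad J\omega^2\ge L^4/\gamma.
\end{equation}
Arrange the layers in a complete $M$-ary tree, and write $v_1,\ldots,v_M$ for
the children of a node $v$. Regard the seed as one independent run of
Lemma~\ref{lem:seed} for each of the $n^{O(1)}$ pairs $(v,\sigma)$. We fix an
outcome in which $S_v\le GD_v$ everywhere.

\subsection{Partitioning the states}
We group states by a Whitney-type decomposition. A \emph{dyadic square} has a
power of two as its side, and both coordinates of its \emph{corner} (its least
point) are multiples of the side. We ignore its points that are not states.

\begin{lemma}[Cells]\label{lem:cells}
Let $\psi$ be a positive $1$-Lipschitz function on states, let
$\psi\le\tilde\psi\le\Gamma\psi\le n^{O(1)}$, and let $0<\delta\le1$. The states
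can be partitioned into dyadic squares so that the square containing $\sigma$
has diameter at most $\delta\psi(\sigma)$ and side at least
$\delta\psi(\sigma)/(12\Gamma)$. This square can be found with $O(\log n)$
evaluations of $\tilde\psi$.
\end{lemma}

\begin{proof}
Call a square with side $\ell$ and corner $\pi$ \emph{small} if $\ell=1$ or
$4\Gamma\ell\le\delta\tilde\psi(\pi)$. Take the maximal small squares, and
consider the one containing $\sigma$. If $\ell=1$, its diameter is zero.
Otherwise, $4\ell\le\delta\psi(\pi)\le\delta\psi(\sigma)+2\ell$, which bounds
the diameter. The enclosing square of side $2\ell$ is not small, so
$8\Gamma\ell>\delta(\psi(\sigma)-4\ell)$. This bounds the side.
\end{proof}

The \emph{fine cells} of $v$ are those obtained with
$(\psi,\tilde\psi,\Gamma,\delta)=(D_v,S_v,G,1/Q)$. Let $[\sigma]$ be the corner
of the fine cell containing $\sigma$, so that
$\norm{\sigma-[\sigma]}\le D_v(\sigma)/Q$. We call these corners \emph{net
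states}. A \emph{table} $A$ gives a certified value for each net state of each
node. It extends to all states by
\begin{equation}\label{eq:extend}
 A_v(\sigma):=A_v([\sigma])+\norm{\sigma-[\sigma]}.
\end{equation}
It is an \emph{$F$-table} if $A_v\le FD_v$ everywhere. The seed values at net
states form a $2G$-table. Until the end of Section~\ref{sec:improve}, we fix an
$F$-table $A$ with $1\le F\le2G$.

\subsection{Nearly subadditive values}

\begin{lemma}[Reference values]\label{lem:ref}
There are certified values $U_v(\sigma)$, for all nodes and states, with the
following properties:
\begin{enumerate}
\item We have $U^*_v\le U_v\le U^*_v+D_v/Q$ for a $1$-Lipschitz function
$U_v^*$ with $D_v\le U_v^*\le FD_v$. At a leaf, $U_v\le(1+\gamma)D_v$.
\item If $\sigma_1,\ldots,\sigma_M$ is a chain over the children of $v$ with
jump cost $x$ for $\sigma$, then
\[
 U_v(\sigma)\le\sum_iU_{v_i}(\sigma_i)+x+2FD_v(\sigma)/J.
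\]
\item Computing $U_v(\sigma)$ takes $(M^JQ)^{O(1)}$ operations and queries to
$S$ and $A$ in the subtree of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Exact averages.}
Lower the leaf entries of $A$ to their oracle values with accuracy $1/Q$,
wherever those are smaller. Then $A_v\le(1+4/Q)D_v$ at leaves. For $k\ge0$,
consider chains over the descendants of $v$ at depth $k$, or over its leaves if
$v$ has height below $k$. Let $U^k_v(\sigma)$ be the least sum of the
$A$-values of such a chain and its jump cost for $\sigma$. This function is
$1$-Lipschitz and lies between $D_v$ and $FD_v$. Put
$U_v^*:=\frac1J\sum_{k<J}U_v^k$. Concatenating chains gives
$U^{k+1}_v(\sigma)\le\sum_iU^k_{v_i}(\sigma_i)+x$. Averaging over $k$, we get
\[
 U_v^*(\sigma)\le\sum_iU^*_{v_i}(\sigma_i)+x+U_v^0(\sigma)/J.
\]
It remains to compute certified values for the $U_v^k(\sigma)$ with additive
error at most $D_v(\sigma)/Q$; their average is $U_v(\sigma)$.

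\emph{Rounding a chain.}
Let $\tau$ be a power of two. We claim that rounding both coordinates of a
state down to multiples of $\tau$ raises its $A$-value by at most $Q^2\tau$. If
its fine cell has side at least $\tau$, the state stays in that cell and moves
toward the corner, so the value does not rise. Otherwise, its $D$-value is at
most $12GQ\tau$, and the new $A$-value is at most
$2G(12GQ+2)\tau\le Q^2\tau$.

Take the largest power of two $\tau\le\max\{1,S_v(\sigma)/(M^JQ^4)\}$. Rounding
an optimal chain changes nothing if $\tau=1$. Otherwise, it adds at most
$M^J(Q^2+2)\tau\le D_v(\sigma)/Q$. Since $A$-values dominate drifts, all
coordinates of that chain are within $2GS_v(\sigma)$ of the first coordinate of
$\sigma$. Thus $(M^JQ)^{O(1)}$ positions are relevant, and a shortest-path
computation finds the best rounded chain.
\end{proof}

In particular, $U_v\le2FD_v$ and
\begin{equation}\label{eq:lip}
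 |U_v(\sigma)-U_v(\sigma')|\le\norm{\sigma-\sigma'}
 +\max\{D_v(\sigma),D_v(\sigma')\}/Q.
\end{equation}
The \emph{coarse cells} of $v$ are those of Lemma~\ref{lem:cells} with
$(\psi,\tilde\psi,\Gamma,\delta)=(U_v^*,U_v,2,\rho)$. If a coarse cell $C$
contains a state of reference value $u$, then
\begin{equation}\label{eq:coarse}
 \diam C\le\rho u,\qquad \text{$C$ has side at least }\rho u/48,\qquad
 u/2\le U_v\le2u\text{ on }C.
\end{equation}
The fine cell of a net state in $C$ has side at least $u/(96G^2Q)$. Hence these
net states lie on a known lattice that has at most $Q^4$ points in $C$, and we
can enumerate them.

\section{Predicting an optimal route}

Let $v$ be an internal node, and let $\sigma=(y,y')$ be a net state. Write
$u:=U_v(\sigma)$ and $\theta:=\Delta(\sigma)/u\in[-1,1]$. A position is
\emph{admissible} if it is within $2u$ of $y$ and is a multiple of
$\tau:=\max\{1,\lfloor u/Q^2\rfloor\}$. There are $O(Q^2)$ such positions. A
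\emph{route} is a sequence $y=y_0,y_1,\ldots,y_M=y'$ whose interior positions
are admissible. Its child states are $\sigma_i:=(y_{i-1},y_i)$, and we write
$u_i:=U_{v_i}(\sigma_i)$. The route is \emph{balanced} if
\[
 \sum_iu_i\le(1+\omega)u\qquad\text{and}\qquad
 \sum_i|\Delta(\sigma_i)-\theta u_i|\le\omega u.
\]
A pair $(v,\sigma)$ is \emph{settled} if
$U_v(\sigma)\le(1+\gamma F)D_v(\sigma)$. All pairs at leaves are settled. The
algorithm never needs to recognize settled pairs.

\begin{lemma}[Balanced routes are close]\label{lem:close}
If $(v,\sigma)$ is unsettled, then any two balanced routes differ by at most
$r:=\rho u/(sM)$ in every coordinate.
\end{lemma}

\begin{proof}
Since the pair is unsettled, $|\theta|\le1/(1+\gamma)\le1-\gamma/2$. Also,
$2FD_v(\sigma)/J\le2u/(\gamma J)\le\omega u$ by~\eqref{eq:param}. Fix $j$, and
let $x$ be the distance between the $j$th positions of the two routes. Let
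$a\le a'$ be their respective sums $\sum_{i\le j}u_i$. Balance gives
$x\le|\theta|(a'-a)+2\omega u$.

Form a chain from the first $j$ child states of the first route and the
remaining child states of the second. Its jump cost is $x$, so
Lemma~\ref{lem:ref}(2) gives
\[
 u\le a+\bigl((1+\omega)u-a'\bigr)+x+\omega u.
\]
Hence $a'-a\le x+2\omega u$ and $x\le|\theta|x+4\omega u$. It follows that
$x\le8\omega u/\gamma=r$.
\end{proof}

For the analysis, fix an optimal path for each unsettled pair $(v,\sigma)$.
Rounding its positions between children down to multiples of $\tau$ gives the
\emph{comparison route}. Its child states satisfy
$\sum_iD_{v_i}(\sigma_i)\le D_v(\sigma)+2M(\tau-1)\le(1+1/Q)D_v(\sigma)$.

The \emph{comparison tree} of a pair $(v_0,\sigma_0)$, with $\sigma_0$ a net
state, is defined recursively. A settled pair is terminal, and an unsettled
pair has the children $(v_i,[\sigma_i])$ given by its comparison route. Put
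$D_0:=D_{v_0}(\sigma_0)$. The sum of the $D$-values over any one level of this
tree, or over all its terminal pairs, is at most
\begin{equation}\label{eq:level}
 (1+1/Q)^{2H}D_0=(1+O(H/Q))D_0.
\end{equation}

\begin{lemma}[Unbalanced comparison routes]\label{lem:energy}
The total of $\sum_iu_i$, over all pairs of the comparison tree whose
comparison route is unbalanced, is $O(\gamma FTD_0)$.
\end{lemma}

\begin{proof}
\emph{A potential.}
Let $\Psi_v(\sigma):=2U_v(\sigma)+\Delta(\sigma)^2/U_v(\sigma)$, so that
$0\le\Psi_v\le6FD_v$. At an unsettled pair, the drifts of the child states sum
to $\theta u$. Expanding the squares therefore gives
\[
 \sum_i\Psi_{v_i}(\sigma_i)-\Psi_v(\sigma)
 =(2-\theta^2)\Bigl(\sum_iu_i-u\Bigr)
 +\sum_i\frac{(\Delta(\sigma_i)-\theta u_i)^2}{u_i}.
\]
Let $\xi$ be this quantity plus $4FD_v(\sigma)/J$. Since
$\sum_iu_i-u\ge-2FD_v(\sigma)/J$ by Lemma~\ref{lem:ref}(2),
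\[
 \xi\ge\max\Bigl\{0,\sum_iu_i-u\Bigr\}
 +\sum_i\frac{(\Delta(\sigma_i)-\theta u_i)^2}{u_i}\ge0.
\]
If $\xi\le\omega^2u/2$, then the route is balanced, by the Cauchy--Schwarz
inequality. For an unbalanced route, we thus have
$\sum_iu_i\le u+\xi\le3\xi/\omega^2$.

\emph{Summing over the tree.}
The partial derivatives of $(x,u)\mapsto2u+x^2/u$ have absolute value at most
$2$ on the cone $|x|\le u$. By~\eqref{eq:lip}, replacing $\sigma_i$ with
$[\sigma_i]$ changes $\Psi_{v_i}$ by $O(D_{v_i}(\sigma_i)/Q)$. Up to these
errors, the potentials telescope. By~\eqref{eq:level}, the sum of all $\xi$ is
\[
 O(FD_0+FHD_0/J+HD_0/Q)=O(FHD_0/J).
\]
Finally, $H/(J\omega^2)\le\gamma T$ by~\eqref{eq:param}.
\end{proof}

\section{Improving a table}\label{sec:improve}

This section proves the accuracy of one phase and bounds its recursive calls.

\begin{proposition}[One phase]\label{prop:phase}
From the $F$-table $A$, the construction below defines a random table that is a
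$(1+O(\gamma F))$-table with high probability.
\end{proposition}

\subsection{Tracking decreasing losses}
The next lemma applies exponential weights with hints~\cite{RS13} to each
midpoint of a route. A correction term, in the style of~\cite{SL14}, charges
the error of the hints to the route with which we compare.

\begin{lemma}[Tracking]\label{lem:track}
Let $\cY_0,\ldots,\cY_M$ be sets of size at most $K$, with
$|\cY_0|=|\cY_M|=1$, and let $0<\kappa\le1$. For $t\in[0\dd T]$ and
$i\in[1\dd M]$, fix losses $\ell_{t,i}\ge0$ on $\cY_{i-1}\times\cY_i$ that do
not increase with $t$. Suppose that $m_{t,i}-e_i\le\ell_{t,i}\le m_{t,i}$ for
known numbers $m_{t,i}$ and $e_i>0$. For $R\in\prod_j\cY_j$, put
$\ell_t(R):=\sum_i\ell_{t,i}(R_{i-1},R_i)$. A randomized procedure outputs
numbers $a_1,\ldots,a_T$ with the following guarantees:
\begin{enumerate}
\item Computing $a_t$ requires only the data of earlier rounds, the numbers
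$m_{t,i}$ and $e_i$, and one value of each $\ell_{t,i}$.
\item We have $a_t=\sum_i\ell_{t_i,i}(R_{i-1},R_i)$ for some $R$ and some
$t_i\le t$. In particular, $a_t\ge\sum_i(m_{t,i}-e_i)$.
\item For every $R$,
\[
 \E\sum_{t=1}^Ta_t\le\sum_{t=1}^T\ell_t(R)
 +\Bigl(\kappa\,\ell_0(R)+\frac{\ln K}{\kappa}\sum_ie_i\Bigr)\log M.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The procedure.}
Arrange $[1\dd M]$ in a complete binary tree. For a node $I=[j+1\dd j']$, let
$m_{t,I}$ and $e_I$ be the sums over $i\in I$. We define values
$\ell_{t,I}(a,b)$ for $(a,b)\in\cY_j\times\cY_{j'}$. For singletons, these are
the given losses. If $I$ has halves $I'$ and $I''$, then for each midpoint $x$
write $l_t(x):=\ell_{t,I'}(a,x)+\ell_{t,I''}(x,b)$, and set
\[
 \ell_{0,I}(a,b):=\min_xl_0(x),\qquad
 \ell_{t,I}(a,b):=\min\{\ell_{t-1,I}(a,b),\,l_t(x_t)\},
\]
where $x_t$ is chosen below. The output $a_t$ is the value at the root. By
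induction, all values are nonincreasing in $t$, have the form described in~(2),
and lie in $[m_{t,I}-e_I,m_{t,I}]$.

Define the hint $h_t:=\min\{l_{t-1},m_{t,I}\}$ and its error $d_t:=h_t-l_t$.
Then $0\le d_t\le\min\{e_I,\,l_{t-1}-l_t\}$. Put $\nu:=\kappa/e_I$ and
$\Xi_t:=\sum_{t'=1}^t(l_{t'}+\kappa d_{t'})$. Using fresh randomness for each
$(t,I,a,b)$, draw $x_t=x$ with probability proportional to
$\exp(-\nu(\Xi_{t-1}(x)+h_t(x)))$. This distribution involves no loss of round
$t$. Following the drawn midpoints down from the root proves~(1).

\emph{One midpoint.}
Condition on all values for $I'$ and $I''$, and let
$\Phi(\Xi):=-\nu^{-1}\ln\sum_xe^{-\nu\Xi(x)}$. Since
$\Xi_t=\Xi_{t-1}+h_t-(1-\kappa)d_t$,
\[
 \Phi(\Xi_t)-\Phi(\Xi_{t-1})
 =\nu^{-1}\ln\E e^{\nu h_t(x_t)}-\nu^{-1}\ln\E e^{\nu(1-\kappa)d_t(x_t)}
 \ge\E h_t(x_t)-\E d_t(x_t)=\E l_t(x_t).
\]
Here we used Jensen's inequality for the first term. For the second, we used
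$e^{(1-\kappa)z}\le1+z$ for $0\le z\le\kappa$. Now $\Phi(0)\ge-\nu^{-1}\ln K$,
and every $x$ satisfies $\Phi(\Xi_T)\le\Xi_T(x)$ and $\sum_td_t(x)\le l_0(x)$.
Therefore
\[
 \E\sum_{t=1}^T\ell_{t,I}(a,b)\le\sum_{t=1}^Tl_t(x)+\kappa\,l_0(x)+e_I\ln K/\kappa.
\]

\emph{The whole route.}
Apply this bound at every $I$, with $a,x,b$ taken from $R$. Then
$l_0(x)\le\sum_{i\in I}\ell_{0,i}(R_{i-1},R_i)$. Summing over the $\log M$
levels proves~(3).
\end{proof}

\subsection{The rounds}
For $t\in[0\dd T]$, we define a table $V_t$, extended by~\eqref{eq:extend}. We
also define a value $W_t(v,C)$ for each coarse cell $C$ that contains a net
state. It is certified for all states of $C$, and we write
$W_t(v,\sigma):=W_t(v,C)$ for $\sigma\in C$. The definitions proceed by
induction on $t$ and on the height of $v$. Below, $\sigma$ is a net state and
$u=U_v(\sigma)$. Initially,
\[
 V_0(v,\sigma):=u,\qquad
 W_0(v,C):=\diam C+\min_{\text{net }\sigma\in C}U_v(\sigma).
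\]

\paragraph{Guides and ceilings.}
If $v$ is internal and $\sigma$ has a balanced route, the lexicographically
first one is its \emph{guide}. Let $\zeta_i$ be the child states of the guide,
and put $b_i:=U_{v_i}(\zeta_i)$ and $r:=\rho u/(sM)$. For $0<j<M$, let $\cY_j$
consist of the admissible positions within $r$ of the guide's $j$th position.
The sets $\cY_0$ and $\cY_M$ contain the respective endpoints of $\sigma$. Put
$\mathcal B_i:=\{[\sigma']:\sigma'\in\cY_{i-1}\times\cY_i\}$. Each such $\sigma'$
is within $2r$ of $\zeta_i$, and $3u/Q\le r$. Hence, by~\eqref{eq:lip},
\begin{equation}\label{eq:box}
 \norm{\pi-\zeta_i}\le3r\quad\text{and}\quad|U_{v_i}(\pi)-b_i|\le4r
 \qquad\text{for }\pi\in\mathcal B_i.
\end{equation}
Child $i$ is \emph{major} if $b_i\ge u/(sM)=r/\rho$, and \emph{minor}
otherwise. Define the \emph{ceilings}
\[
 m_{t,i}:=\begin{cases}
 5r+\min_{\pi\in\mathcal B_i}W_t(v_i,\pi)&\text{if $i$ is major},\\
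 2r+b_i&\text{if $i$ is minor},\end{cases}
 \qquad m_t(\sigma):=\sum_im_{t,i}.
\]
The value $m_{t,i}$ is certified for every state in $\cY_{i-1}\times\cY_i$, so
$m_t(\sigma)$ is certified for $\sigma$.

Round $t\ge1$ has three steps. Any term that needs a missing route or guide is
taken to be $+\infty$.

\paragraph{Step 1: using the previous round.}
Let $P_t(\sigma)$ be the minimum of $V_{t-1}(v,\sigma)$ and of the sums
$\sum_iV_{t-1}(v_i,\sigma_i)$ over all routes for $\sigma$.

\paragraph{Step 2: searching a coarse cell.}
For the triple $(t,v,C)$, draw $k_1,\ldots,k_M$ independently and uniformly
from $[1\dd M]$, conditioned on $\sum_i1/k_i\le2(1+\ln M)$. By Markov's
inequality, this event has probability at least $1/2$. For each net state
$\sigma\in C$ with a guide and each of its major children, put
$p_i:=\min\{1,\lfloor sMb_i/u\rfloor/M\}$. Call $i$ \emph{sampled} for $\sigma$
if $k_i\le Mp_i$. Choose a state $\hat\sigma$ that minimizes
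\[
 \hat m_t(\sigma):=\sum_{i\text{ minor}}m_{t,i}+\sum_{i\text{ sampled}}m_{t,i}/p_i.
\]
Compute $m_t(\hat\sigma)$ exactly, and set
\[
 W_t(v,C):=\min\Bigl\{W_{t-1}(v,C),\ \diam C+m_t(\hat\sigma),\
 \diam C+\min_{\text{net }\sigma\in C}P_t(\sigma)\Bigr\}.
\]

\paragraph{Step 3: learning near the guide.}
For each $\sigma$ with a guide, run an independent copy of
Lemma~\ref{lem:track} across the rounds. Use the sets $\cY_j$, the ceilings
$m_{t,i}$, and
\[
 \ell_{t,i}(\sigma'):=\min\{V_t(v_i,\sigma'),m_{t,i}\},\qquad
 e_i:=\eta b_i+6r+u/(sM),\qquad\kappa:=\sqrt\eta.
\]
With $a_t$ denoting its output, set
\begin{equation}\label{eq:fine}
 V_t(v,\sigma):=\max\bigl\{W_t(v,\sigma)-\eta u,\ \min\{P_t(\sigma),a_t\}\bigr\}.
\end{equation}
The outer maximum keeps $V_t$ close to $W_t$, which the parent uses as a hint.

\begin{lemma}[Invariants]\label{lem:inv}
On every outcome of the rounds, the following statements hold:
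\begin{enumerate}
\item The values $V_t$ and $W_t$ are certified and do not increase with $t$.
For $t\ge1$, we have $V_t(v,\sigma)\le P_t(\sigma)$.
\item We have $V_t(v,\sigma)\ge W_t(v,\sigma)-\eta u$ and
$W_t(v,\sigma)\le(1+\rho)u$.
\item The losses in Step~3 satisfy the hypotheses of Lemma~\ref{lem:track}.
Moreover, $\sum_ie_i\le(\eta+\rho)u$, and $m_{t,i}\le2b_i$ for major $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (1) and (2) for the children. The losses are then certified and
nonincreasing. For a major child, \eqref{eq:box} gives
\[
 V_t(v_i,\sigma')\ge W_t(v_i,[\sigma'])-\eta(b_i+4r)\ge m_{t,i}-e_i
\]
and $m_{t,i}\le5r+(1+\rho)(b_i+4r)\le2b_i$. For a minor child,
$m_{t,i}-e_i\le0$. Finally,
$\sum_ie_i\le\eta(1+\omega)u+(6\rho+1)u/s\le(\eta+\rho)u$. This proves~(3).

At $v$, the value $a_t$ is certified by Lemma~\ref{lem:track}(2), so all new
values are certified. Step~2 and~\eqref{eq:coarse} give
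\begin{equation}\label{eq:refresh}
 W_t(v,\sigma)\le P_t(\sigma)+\rho u.
\end{equation}
As $\rho\le\eta$, this implies
$V_t(v,\sigma)\le P_t(\sigma)\le V_{t-1}(v,\sigma)$. The other claims follow
directly from the definitions and~\eqref{eq:coarse}.
\end{proof}

\subsection{Accuracy}
The values at a node depend only on the draws in its subtree. Conditioning on
the draws at the proper descendants of $v$ thus fixes all ceilings and losses
at $v$, without affecting the draws at $v$. We use this conditioning in the
next two proofs.

\begin{lemma}[Cell search]\label{lem:search}
For each $(t,v,C)$, with probability at least $1-1/Q$, every net state
$\sigma\in C$ with a guide satisfies $W_t(v,C)\le m_t(\sigma)+4\rho u$.
\end{lemma}

\begin{proof}
First drop the condition on $\sum_i1/k_i$. Then $\hat m_t(\sigma)$ is an
unbiased estimate of $m_t(\sigma)$. If $p_i<1$, then $p_i\ge sb_i/(2u)$, so the
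random terms are independent and lie in $[0,4u/s]$. Their means sum to at most
$2\sum_ib_i\le4u$. By Bernstein's inequality, the error exceeds $\rho u$ with
probability at most $2e^{-\rho^2s/35}$. There are at most $Q^4$ states to
consider, and restoring the condition at most doubles the failure probability.
By the choice of $s$, all estimates are accurate with probability at least
$1-1/Q$. In that case $m_t(\hat\sigma)\le m_t(\sigma)+3\rho u$
by~\eqref{eq:coarse}, and $\diam C\le\rho u$.
\end{proof}

Define $\mathcal V_v(\sigma):=\E\sum_{t=1}^TV_t(v,\sigma)$.

\begin{lemma}[Delay at one node]\label{lem:delay}
Let $(v,\sigma)$ be unsettled, and let $\sigma_i$ be the child states of its
comparison route. Then $\mathcal V_v(\sigma)-\sum_i\mathcal V_{v_i}(\sigma_i)$
is at most $2\sum_iu_i$. If the route is balanced, it is at most
$O(\gamma u/L^4)$.
\end{lemma}

\begin{proof}
We have $V_t(v,\sigma)\le P_t(\sigma)\le\sum_iV_{t-1}(v_i,\sigma_i)$, and
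$V_0(v_i,\sigma_i)\le2u_i$ by~\eqref{eq:extend} and~\eqref{eq:lip}. Summing
over $t$ proves the first bound. Now let the route be balanced.

\emph{The learner.}
The state $\sigma$ has a guide, and Lemma~\ref{lem:close} places the comparison
route $R$ in $\prod_j\cY_j$. We have $\ell_0(R)\le4u$, $\sum_ie_i\le2\eta u$,
$\ln K=O(L^2)$, and $\log M=O(L)$. Lemma~\ref{lem:track} gives
\[
 \E\sum_{t=1}^Ta_t\le\sum_i\mathcal V_{v_i}(\sigma_i)+O(L^3\sqrt\eta\,u).
\]

\emph{The outer maximum.}
Suppose that $V_t(v,\sigma)>a_t$. By~\eqref{eq:fine} and~\eqref{eq:refresh},
\[
 V_t(v,\sigma)=W_t(v,\sigma)-\eta u\le V_{t-1}(v,\sigma)-\eta u/2.
\]
Since $V_0(v,\sigma)=u$, there are at most $2/\eta$ such rounds. Recall that
$a_t\ge m_t(\sigma)-(\eta+\rho)u$. If the search in such a round succeeds in
the sense of Lemma~\ref{lem:search}, then $V_t(v,\sigma)-a_t\le5\rho u$. If it
fails, the difference is at most $u$. Hence
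\[
 \E\sum_{t=1}^T\bigl(V_t(v,\sigma)-a_t\bigr)\le10\rho u/\eta+Tu/Q=O(\eta u).
\]
The claim follows because $L^3\sqrt\eta=O(\gamma/L^4)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phase}]
Fix a node $v_0$ and a net state $\sigma_0$, and sum Lemma~\ref{lem:delay} over
their comparison tree. We use~\eqref{eq:level} to bound four contributions.
\begin{enumerate}
\item A terminal pair has
$\mathcal V_v(\sigma)\le TU_v(\sigma)\le T(1+\gamma F)D_v(\sigma)$. These pairs
contribute $T(1+O(\gamma F))D_0$.
\item Pairs with balanced routes contribute
$O(\gamma FHD_0/L^4)=O(\gamma FTD_0)$.
\item Pairs with unbalanced routes contribute $O(\gamma FTD_0)$, by
Lemma~\ref{lem:energy}.
\item Passing from $\sigma_i$ to $[\sigma_i]$ contributes $O(THD_0/Q)$,
by~\eqref{eq:extend}.
\end{enumerate}
Since $V_t$ does not increase with $t$, we obtain
\[
 \E V_T(v_0,\sigma_0)\le\mathcal V_{v_0}(\sigma_0)/T\le(1+O(\gamma F))D_0.
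\]
Certification gives $V_T(v_0,\sigma_0)-D_0\ge0$. By Markov's inequality, this
difference is $O(\gamma FD_0)$ with probability at least $1/2$. The output
table is the entrywise minimum of $V_T$ over $O(\log n)$ independent copies of
the rounds. A union bound covers all $n^{O(1)}$ entries, and the
extension~\eqref{eq:extend} loses only a factor $1+O(1/Q)$.
\end{proof}

\subsection{Counting recursive calls}

\begin{lemma}[Calls made by one entry]\label{lem:calls}
There is $\Lambda=(L/\gamma)^{O(1)}$ such that an entry of $W_t$ or $V_t$ at
$v$ can be computed with:
\begin{enumerate}
\item at most $\Lambda M$ calls to round-$t$ entries at the children;
\item $Q^{O(1)}$ calls to $S$, $U$, and entries of earlier rounds, at $v$ and
its children;
\item $Q^{O(M)}$ further operations.
\end{enumerate}
\end{lemma}

\begin{proof}
A coarse cell has at most $Q^4$ net states, and each of them has $O(Q^4)$
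possible states per child. We find guides and the values $P_t$ by trying all
routes. This proves (2) and~(3). For~(1), we use the fact that a square of side
$x$ meets $O(1+x^2/\ell^2)$ disjoint dyadic squares of side at least $\ell$.

\emph{One state.}
For a major child, $\mathcal B_i$ has diameter at most $6\rho b_i$.
By~\eqref{eq:coarse} and~\eqref{eq:box}, the coarse cells that meet it have
side $\Omega(\rho b_i)$, so there are $O(1)$ of them. Thus all ceilings of one
state take $O(M)$ calls. This covers $m_t(\hat\sigma)$ and the hints in Step~3.
The learner makes $M$ further calls to $V_t$.

\emph{The sampled children.}
Let $u_C$ be the reference value at the corner of $C$, and fix $i$. Group the
states of $C$ for which $i$ is sampled according to the power of two $b$ with
$b\le b_i<2b$. Then $k_iu_C/(4sM)\le b\le4u_C$. For one value of $b$, consider
all states in the sets $\mathcal B_i$ of the group. Their first coordinates lie
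in a common interval of length $O(u_C)$. Their drifts have absolute value
$O(b)$, because reference values dominate drifts. So $O(u_C/b)$ squares of side
$b$ cover them. Their coarse cells have side $\Omega(\rho b)$, and hence number
$O(u_C/(\rho^2b))$.

Summing over $b$ gives $O(sM/(\rho^2k_i))$ distinct calls to child $i$. By the
condition imposed on the $k_i$, the total is $O(sM\rho^{-2}\log M)$. An entry
of $V_t$ also needs one entry of $W_t$ at $v$, whose calls we have just
counted.
\end{proof}

\section{The algorithm for layered instances}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
\emph{The algorithm.}
Start from the seed, a $2G$-table, and apply Proposition~\ref{prop:phase}
repeatedly with fresh randomness. For a suitable $\gamma=\Theta(\eps)$, each
phase replaces $F$ with $1+\eps F/8$. After $O(\log G)=O(L^2)$ phases, we have
$F\le1+\eps/2$ with high probability. Query the final table at the root and
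return the path behind the answer. Padding loses a further factor $1+1/n$.

Only the entries reached from this query are computed. Each entry and each
random choice is stored when first needed, so all calls see the same tables.

\emph{Time for one phase.}
Suppose that an entry of $S$ or $A$ at height $h$ takes time at most
$a(2\Lambda M)^h$, where $a$ also bounds the work in Lemma~\ref{lem:calls}(3).
Initially, we may take $a=n^{O(1/L)}$. By Lemma~\ref{lem:ref}, an entry of $U$
takes time $t_{-1}(h):=a'(2\Lambda M)^h$, where $a'=a(M^JQ)^{O(1)}$. By
Lemma~\ref{lem:calls}, there is $\Pi=Q^{O(1)}$ such that the time $t_j(h)$ for
an entry of round $j$ obeys
\[
 t_j(h)\le\Lambda M\,t_j(h-1)+\Pi\,t_{j-1}(h)+a,
\]
with the first term absent at leaves. Induction gives
$t_j(h)\le a'(4\Pi)^{j+1}(2\Lambda M)^h$. Including the $O(\log n)$ copies, one
phase therefore multiplies $a$ by $2^{O(J\log M+T\log Q)}=2^{O(TL^2)}$.

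\emph{Total time.}
All phases together multiply $a$ by $2^{O(TL^4)}=2^{O(H)}=n^{O(1/L)}$. The
final query thus takes time
\[
 n^{O(1/L)}(2\Lambda M)^H=n^{1+O(\log(L/\eps)/L)}.
\]
To recover the path, follow the pointers of the certified values. Each pointer
leads to an earlier value at the same node or to a chain over descendants, so
this takes $n(\log n)^{O(1)}$ time. If an inaccurate table makes a step
undefined or causes the time bound to be exceeded, stop and return an arbitrary
path. Appendix~\ref{sec:precision} discusses the arithmetic.
\end{proof}

\section{From strings to layers}\label{sec:strings}

Let $w$ be gap-consistent and put $d:=\WED_w(X,Y)$. Exchanging the strings and
the arguments of $w$ if necessary, assume that $n:=|X|\ge N/2$.

\subsection{The layer of a character}
Write $t_j:=\mu_Y(j)$. For $i\in[0\dd n)$ and reals $y,y'$, put
$p:=\mu_X(i)+y$ and $q:=\mu_X(i+1)+y'$, and define
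\[
 \varphi_i(y,y'):=\min\Bigl\{g(X[i])+|q-p|,\
 \min_j\bigl(|p-t_j|+w(X[i],Y[j])+|q-t_{j+1}|\bigr)\Bigr\}.
\]
The first term deletes $X[i]$, and the term with index $j$ pairs it with
$Y[j]$. These terms allow backward movement along $Y$, as does the augmented
alignment graph of~\cite{GK25}.

\begin{lemma}[Character layers]\label{lem:char}
After $O(N)$ preprocessing, the functions $\varphi_i$ have the following
properties:
\begin{enumerate}
\item Each $\varphi_i$ is $1$-Lipschitz, and $\varphi_i(y,y')\ge|y'-y|$.
\item For $0<\delta\le1$, a term of value at most $(1+\delta)\varphi_i(y,y')$
can be found in $O(\delta^{-1}\log N)$ time.
\item Some reals $y_0,\ldots,y_n\in[-d,d]$ with $y_0=0$ and
$y_n=\mu(Y)-\mu(X)$ satisfy $\sum_i\varphi_i(y_i,y_{i+1})\le d$.
\item Given any real sequence with these endpoints, and one term of each
$\varphi_i(y_i,y_{i+1})$, one can construct in $O(N)$ time an alignment whose
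cost is at most the sum of these terms.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a:=X[i]$. Every term is $1$-Lipschitz. Since $y'-y=q-p-g(a)$ and
$t_{j+1}-t_j=g(Y[j])$, condition~\eqref{eq:consistent} shows that every term is
at least $|y'-y|$. This proves~(1).

\emph{Evaluating a layer.}
Let $b:=g(a)+|q-p|$ be the first term, which we may assume to be positive. By
$g(a)\le w(a,Y[j])+g(Y[j])$, term $j$ is at least $b-2g(Y[j])$. If
$g(Y[j])\le\delta b/4$, this is at least $b/(1+\delta)$, and we may ignore $j$.
We may also ignore $j$ if $|p-t_j|\ge b$. For each remaining $j$, the real
interval $[t_j,t_{j+1})$ contains a point $p+k\delta b/4$ with $k$ an integer
and $|k|\le4/\delta+1$. Locate these points among the prefix masses by binary
search, and return the best of the terms found and the first term.

\emph{From an alignment to a sequence.}
Fix an optimal alignment. For $0<i<n$, let $j_i$ be the number of characters of
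$Y$ that it has consumed just after consuming $X[i-1]$. Put $j_0:=0$,
$j_n:=|Y|$, and $y_i:=t_{j_i}-\mu_X(i)$. The part of the alignment between
$(i,j_i)$ and $(i+1,j_{i+1})$ costs at least one of the terms of
$\varphi_i(y_i,y_{i+1})$. The bound $|y_i|\le d$ follows from~(1).

\emph{From a sequence to an alignment.}
The chosen terms describe a walk on the real line from $0$ to $\mu(Y)$. It
stands still during a deletion, passes from $t_j$ to $t_{j+1}$ during a
pairing, and pays for the distance of every other move. Without raising its
cost, we may assume that its other moves are steps between consecutive
boundaries of $Y$. Follow this walk, maintaining an alignment of the processed
prefix of $X$ with the prefix of $Y$ before the current boundary.

A forward step inserts a character. A backward step costs $g(e)$ and removes
the last character $e$ of the prefix of $Y$. If $e$ was inserted, the alignment
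gets no more expensive. If $e$ was paired with $a$, we delete $a$ instead,
which adds $g(a)-w(a,e)\le g(e)$. So the final alignment costs no more than the
walk. It suffices to keep the pairs on a stack, and each pair is pushed and
popped at most once.
\end{proof}

\subsection{Choosing the unit of cost}
To discretize the positions, we need $d$ up to a polynomial factor. For
metrics, a randomized bound of this kind appears in~\cite{DKK26}, based
on~\cite{Kus19}. The following variant is deterministic and needs
only~\eqref{eq:consistent}.

\begin{lemma}[A crude alignment]\label{lem:crude}
An alignment of cost at most $(N^2+1)d$ can be found in $O(N\log N)$ time.
\end{lemma}

\begin{proof}
Let $\mathcal G$ consist of $0$ and the gap costs of the input characters. For
$R\ge0$, let $x(R)$ be the least $x\in\mathcal G$ such that $(x,x+R]$ is
disjoint from $\mathcal G$. Then $x(R)\le NR$. Call a character \emph{heavy} if
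its gap cost exceeds $x(R)$. If both strings have equally many heavy
characters, let $\mathcal A(R)$ be the alignment that pairs them in order and
has no other pairs. Say that $R$ \emph{passes} if $\mathcal A(R)$ is defined
and its pairs cost at most $R$ in total. In that case, $\mathcal A(R)$ costs at
most $(N^2+1)R$.

Every $R\ge d$ passes. Indeed, a heavy character has gap cost above $x(R)+R$.
Leaving it unpaired, or pairing it with a character that is not heavy, costs
more than $R$. An optimal alignment therefore pairs the heavy characters in
order.

Let $R_1<\cdots<R_k$ be the distinct differences between consecutive elements
of $\mathcal G$. Put $R_0:=0$ and $R_{k+1}:=\infty$, and declare that $R_{k+1}$
passes. The map $\mathcal A$ is constant on each interval $[R_j,R_{j+1})$.
Binary search, with $O(N)$ time per test, finds $j$ such that $R_{j+1}$ passes
and either $j=0$ or $R_j$ fails. In both cases $R_j\le d$. If $d<R_{j+1}$, then
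$\mathcal A(R_j)=\mathcal A(d)$ is good enough. Otherwise,
$\mathcal A(R_{j+1})$ is. Return the cheaper of those that are defined.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $N$ is bounded by a constant or $\eps<(\log N)^{-c_0/2}$, the exact
$O(N^2)$-time algorithm meets the claimed bound. Otherwise, compute the
alignment of Lemma~\ref{lem:crude}, and return it if its cost is zero.

\emph{The instance.}
Let $Z$ be the least power of two that is at least $128N^4$. Scale all costs so
that the crude alignment costs $Z/4$. Then $16n/\eps\le16N^2\le d\le Z/4$. For
positions $y,y'\in[0\dd Z)$, define
\[
 f_i(y,y'):=1+\min\bigl\{\varphi_i(y-Z/2,\,y'-Z/2),\ Z+|y'-y|\bigr\}.
\]
These functions satisfy~\eqref{eq:layer}, by Lemma~\ref{lem:char}(1).
Lemma~\ref{lem:char}(2) supplies the oracle; since $1\le f_i\le2Z$, binary
search rounds its answers up to short dyadic numbers. Let
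$\sigma:=(Z/2,\,Z/2+\lfloor\mu(Y)-\mu(X)\rfloor)$, again using binary search.
Rounding and shifting the sequence of Lemma~\ref{lem:char}(3) shows that
$D_{[0\dd n)}(\sigma)\le d+3n$.

\emph{The alignment.}
Apply Theorem~\ref{thm:layers} with accuracy $\eps/4$. Subtract $Z/2$ from the
returned positions, and change the last one to $\mu(Y)-\mu(X)$. Choose a term
for each layer by Lemma~\ref{lem:char}(2) with $\delta=\eps/4$. Return the
alignment of Lemma~\ref{lem:char}(4) and its original cost. This is a valid
alignment on every outcome.

\emph{Approximation.}
With high probability, the path costs at most
$(1+\eps/4)(d+3n)\le(1+\eps/2)d<Z$. Then no layer uses the second term in the
definition of $f_i$. The added constants in the $f_i$ pay for changing the last
position. The alignment therefore costs at most
$(1+\eps/4)(1+\eps/2)d\le(1+\eps)d$. The running time is dominated by
Theorem~\ref{thm:layers}.
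\end{proof}

\appendix
\section{Finite-precision implementation}\label{sec:precision}

Only Section~\ref{sec:strings} handles real numbers. We may replace $\eps$ by a
power of two within a factor of two. In the layered algorithm, table values
arise from oracle answers by sums, differences, minima, maxima, and dyadic
scalings. Each phase lengthens their denominators by $O(L)$ bits. These values,
the thresholds of Lemma~\ref{lem:seed}, and the estimates $\hat m_t$ are thus
rationals of $(\log n)^{O(1)}$ bits. Arithmetic on them and dictionary lookups
cost a polylogarithmic factor in total.

We take the probability $p$ in Lemma~\ref{lem:seed} to be a power of two. The
conditioned draws in Step~2 use rejection sampling, cut off after
$\lceil\log^2n\rceil$ attempts. The distributions in Lemma~\ref{lem:track} are
sampled within total variation distance $2^{-\log^2n}$, by evaluating the
exponentials to polylogarithmically many bits. A run makes polynomially many
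draws, so it agrees with the ideal process with high probability.

If the costs are integers of $O(\log N)$ bits, then
Section~\ref{sec:strings} also uses only rationals of $O(\log N)$ bits. In that
case, Theorem~\ref{thm:main} holds on a word RAM.

\end{document}
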